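\documentclass[12pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsfonts,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

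\title[Gaussian measures for NLS with a non-algebraic power]{Transport of Gaussian
measures for the 1d nonlinear Schr\"odinger equation with a non-algebraic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing Schr\"odinger equation on the circle with nonlinearity
$|u|^{p-1}u$, where $p>\frac32$ is a real number that is not an odd integer. The
initial data are Gaussian with covariance $(1-\Delta)^{-s}$, $s>\frac32$. We show
that the Gaussian measure is quasi-invariant if and only if $s<2p+\frac72$, and we
give the Radon-Nikodym derivative. For $s\geq 2p+\frac72$ and every nonzero time,
the transported measure is neither absolutely continuous nor singular. Its
singular part is exactly the contribution of the solutions that have vanished at
some point of space-time. We also show that $2p+\frac72$ is the almost sure Sobolev
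regularity of these solutions when $s$ is large. The proof combines a linearization
of the nonlinearity in the time variable with a normal form reduction, and computes
the wave emitted by each zero of the solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Tzvetkov \cite{Tz}, many Hamiltonian PDEs have been shown to
preserve the null sets of Gaussian measures. This paper treats the question for a
nonlinearity of limited smoothness. On $\T=\R/2\pi\Z$, consider
\begin{equation}\label{NLS}
\begin{cases}
i\p_tu+\p_x^2u=F(u),\qquad F(u):=|u|^{p-1}u,\\
u|_{t=0}=v,
\end{cases}
\end{equation}
whose Hamiltonian is
\[
H(u)=\frac12\int_\T|\p_xu|^2dx+\frac1{p+1}\int_\T|u|^{p+1}dx .
\]
Throughout, \emph{$p>\frac32$ is a real number that is not an odd integer}, so that
$F$ fails to be smooth at the origin. The nonlinearities $|u|u$ and $|u|^3u$ are
examples.

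\subsection{Description of the problem}
By conservation of $H$ and of the mass, \eqref{NLS} defines a global flow $\Phi(t)$
on $H^1(\T)$. We write $v=\sum_kv_ke^{ikx}$ and
$\norm v_{H^s}^2=\sum_k\jb k^{2s}|v_k|^2$, where $\jb k=(1+k^2)^{1/2}$. Let $\mu_s$
be the law of
\[
\sum_{k\in\Z}\frac{g_k}{\jb k^s}\,e^{ikx},
\]
where the $g_k$ are independent complex Gaussian variables with density
$\pi^{-1}e^{-|g|^2}$. This measure is carried by $H^\sigma(\T)$ exactly when
$\sigma<s-\frac12$, and it then charges every nonempty open subset of that space. We
always assume $s>\frac32$, which is the condition for the data to have finite energy.
The measure is \emph{quasi-invariant} if $\Phi(t)_\#\mu_s\ll\mu_s$ for all $t$.

When $F$ is a polynomial, the known proofs of quasi-invariance expand the derivative
of the $H^s$ norm into multilinear sums, and large values of $s$ are the easiest.
Here there is no such expansion. Moreover, the flow has no reason to preserve the
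regularity of the data when $s$ is large, because a complex function of the two
variables $(t,x)$ can have zeros that are stable under perturbation. Accordingly, we
split $H^1(\T)$ into the sets
\[
\cN_t:=\{v:\ \Phi(\tau)v(x)\neq0\text{ for all }x\in\T\text{ and all $\tau$ between
$0$ and $t$}\},\qquad \cZ_t:=H^1(\T)\setminus\cN_t,
\]
where the times $0$ and $t$ are included. Note that $\Phi(t)\cN_t=\cN_{-t}$.

\subsection{Formal computation and main results}
Formally $d\mu_s=Z^{-1}e^{-\norm v_{H^s}^2}dv$, and the flow preserves $dv$. The
density of $\Phi(t)_\#\mu_s$ should therefore be
$\exp(\norm v_{H^s}^2-\norm{\Phi(-t)v}_{H^s}^2)$. Both norms are infinite, so we
take the difference one frequency block at a time. Fix an even smooth partition of
unity $1=\sum_K\psi_K$, indexed by $K\in\{1,2,4,\dots\}$, with $0\le\psi_K\le1$. We
take $\psi_1$ supported in $[-2,2]$ and, for $K\geq2$, $\psi_K=\psi(\cdot/K)$
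supported in $\{K/2\le|k|\le2K\}$. Set
\begin{equation}\label{defD}
E_K(v):=\sum_k\psi_K(k)\jb k^{2s}|v_k|^2,\qquad
D_t(v):=\sum_K\big(E_K(\Phi(t)v)-E_K(v)\big),
\end{equation}
with the convention $D_t(v)=0$ if the series is not absolutely convergent.

To guess the effect of a zero, suppose that $u\approx a(t-t_0)+b(x-x_0)$ near
$(t_0,x_0)$, with $a,b\in\C$ linearly independent over $\R$. Then $F(u)$ is close to
a homogeneous function of degree $p$ in two variables, whose Fourier transform is
homogeneous of degree $-p-2$. Duhamel's formula evaluates this transform at time
frequency $k^2$. The zero should thus emit a free wave with Fourier coefficients of
size $|k|^{-2p-4}$. Such a wave lies in $H^s$, the Cameron-Martin space of $\mu_s$,
exactly when $s$ is smaller than
\[
s_*:=2p+\frac72 .
\]
Our results confirm this prediction, including at the endpoint.

\begin{thm}\label{thm1}
Let $\frac32<s<s_*$ and $t\in\R$. The series defining $D_t$ converges absolutely
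$\mu_s$-almost surely, and
\[
\Phi(t)_\#\mu_s=e^{-D_{-t}}\mu_s .
\]
\end{thm}

\begin{thm}\label{thm2}
Let $s\geq s_*$ and $t\neq0$. Then $0<\mu_s(\cZ_t)<1$, the series defining $D_t$
converges absolutely almost everywhere on $\cN_t$, and
\[
\Phi(t)_\#(\one_{\cN_t}\mu_s)=\one_{\cN_{-t}}e^{-D_{-t}}\mu_s,\qquad\qquad
\Phi(t)_\#(\one_{\cZ_t}\mu_s)\perp\mu_s .
\]
\end{thm}

Theorem~\ref{thm2} gives the Lebesgue decomposition of $\Phi(t)_\#\mu_s$. In
particular:

\begin{cor}
For $s>\frac32$ and $t\ne0$, we have $\Phi(t)_\#\mu_s\ll\mu_s$ if and only if
$s<2p+\frac72$.
\end{cor}

All the results we know for \eqref{NLS} with $s>\frac32$ concern odd integer powers.
For the quintic equation, Planchon, Tzvetkov and Visciglia \cite{PTV} proved
quasi-invariance for even integers $s$. Knezevitch \cite{Kn1} obtained it for all
$s>\frac32$, with a formula for the density, and then went below the energy level
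\cite{Kn2,Kn3}. Polynomial nonlinearities on $\T^2$ and $\T^3$ are treated in
\cite{TV,ST}. Non-algebraic powers do appear in the study of Gibbs-type measures,
where the relevant energy is the Hamiltonian itself (see \cite{Bo94,BT}), and in the
probabilistic Cauchy theory \cite{Luo}. Singular transport has been proved in the
absence of dispersion \cite{OST}, for rough measures under the Szeg\H{o} flow
\cite{CT}, and in high dimension \cite{Coe}. In Theorem~\ref{thm2}, by contrast, the
obstruction is that the measure is too smooth, and it affects only part of the mass.

Our last result concerns regularity. Cazenave, Dickstein and Weissler \cite{CDW}
showed that smooth data need not give smooth solutions when $F$ is not smooth. Pineau
and Taylor \cite{PT} then proved that, on $\R^d$ and for $p\ge\frac32$, the upper
threshold for well-posedness in $H^\sigma$ is $\sigma=p+\frac52$. At a given time,
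typical periodic solutions are smoother than this by $p+1$ derivatives.

\begin{thm}\label{thm3}
Let $s>s_*+\frac12$ and $t\neq0$. For $\mu_s$-almost every $v\in\cN_t$, we have
$\Phi(t)v\in H^\sigma(\T)$ if and only if $\sigma<s-\frac12$. For $\mu_s$-almost
every $v\in\cZ_t$, we have $\Phi(t)v\in H^\sigma(\T)$ if and only if
$\sigma<2p+\frac72$.
\end{thm}

Let us describe the method and its sources. As in \cite{DT,Kn1}, we obtain the
density as a limit of the densities of truncated flows, which reduces
Theorem~\ref{thm1} to a pathwise bound on the energy increments. To prove this bound
we linearize $F(u)$ in the manner of Bony \cite{Bony}, but in the time variable only.
Time regularity is a classical substitute for space regularity when $F$ is rough
\cite{Kato,PT}. The linear part is handled by a modified energy. Its multiplier is
the two-frequency analogue of the quotient $\psi_{2s}/\Omega$ used in \cite{ST,Kn1}.
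We also use that the equation is smoothing once a phase is removed, a phenomenon
known for polynomial nonlinearities \cite{ET,McC}. The singular part of the
linearization error is concentrated near the zeros of $u$. We estimate it in
$L^1_{t,x}$ and pair it with an $L^\infty_{t,x}$ bound on the high frequencies. This
pairing is what reaches the exponent $s_*$.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:det} introduces the truncated system and states the two
deterministic propositions on which everything rests. Section~\ref{sec:zeros} shows
that their hypotheses hold with high probability. We identify the absolutely
continuous part of the transported measure in Section~\ref{sec:ac} and its singular
part in Section~\ref{sec:sing}. Section~\ref{sec:tools} collects the tools for the
energy estimates, and Section~\ref{sec:proofs} proves the deterministic propositions.
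The Cauchy theory is in Appendix~\ref{app}.

\subsection{Further remarks}
\begin{rem}
The assumption $p>\frac32$ ensures that $F'(u)\in H^{\frac12+}(\T)$ when
$u\in H^1(\T)$, and that \eqref{param} below allows some $\gamma<2$. We prove nothing
for $1<p\le\frac32$ or for $s\le\frac32$.
\end{rem}

\begin{rem}
The sign of the nonlinearity matters only for the global $H^1$ bound. The results
therefore hold for the focusing equation when $p<5$.
\end{rem}

\begin{rem}
Theorem~\ref{thm3} is a statement about a fixed time. We do not claim that the
solution is bounded in $H^\sigma$, for $\sigma$ close to $s_*$, near the times at
which it vanishes.
\end{rem}

\section{The truncated system and its deterministic properties}\label{sec:det}

If $u(t)$ solves \eqref{NLS}, so does $\overline{u(-t)}$, and conjugation preserves
$\mu_s$ and $E_K$. It is thus enough to prove our estimates at a time $T>0$. We fix
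$\kappa$ such that
\begin{equation}\label{kappa}
\tfrac12<\kappa<\min\big(p-1,\tfrac34\big),\qquad 2\kappa<s-\tfrac12 .
\end{equation}
The real differential of $F$ is
\[
F'(w)h=V(w)h+W(w)\bar h,\qquad V(w)=\tfrac{p+1}2|w|^{p-1},\quad
W(w)=\tfrac{p-1}2|w|^{p-3}w^2 .
\]
It will be important that $V$ is real. Along a solution $u$ we write $V=V(u)$ and
$W=W(u)$. Subscripts denote Fourier coefficients in $x$, and we set
\[
\Theta(t):=\int_0^tV_0(t')\,dt',\qquad \varphi_k(t,x):=k^2t-kx .
\]
The letter $\Delta_K$ denotes the Fourier multiplier with symbol $\psi_K$.

\subsection{The truncated system}
Let $\Pi_N$ be the projector on the frequencies $|k|\le N$, with
$\Pi_\infty=\mathrm{Id}$. For $N\in\N\cup\{\infty\}$, let $\Phi_N(t)v$ be the
solution of
\begin{equation}\label{NLSN}
i\p_tu+\p_x^2u=\Pi_NF(u),\qquad u(0)=\Pi_Nv .
\end{equation}
Thus $u=\Pi_Nu$ and $\Phi_\infty=\Phi$. The following lemma is proved in
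Appendix~\ref{app}.

\begin{lem}\label{cauchy}
Let $I$ be a compact interval, and let $v,v'$ lie in a bounded subset of $H^1(\T)$.
Set $u=\Phi_N(\cdot)v$. The following hold uniformly in $N\le\infty$.
\begin{enumerate}
\item[(a)] $u$ is bounded in $L^\infty(\R;H^1)$. The map $w\mapsto F'(w)$ sends
bounded sets of $H^1$ to bounded sets of $H^{\kappa'}$ for all
$\kappa'<\min(p-1,1)$.
\item[(b)] $\sup_I\norm{\Phi_N(t)v-\Phi_N(t)v'}_{H^\kappa}\lesssim
\norm{v-v'}_{H^\kappa}$. Moreover, $\Phi_N(\cdot)v\to\Phi(\cdot)v$ in
$C(I;H^\kappa)$ as $N\to\infty$.
\item[(c)] $\sup_I(\norm u_{H^{2\kappa}}+\norm{F(u)}_{H^{2\kappa}})\lesssim
\norm{u(0)}_{H^{2\kappa}}$.
\item[(d)] $\Phi(t)$ preserves $H^{2+\kappa}$, and $v\mapsto\Phi(\cdot)v$ is
continuous from $H^{2+\kappa}$ to $C^1(I\times\T)$.
\end{enumerate}
\end{lem}

\subsection{The energy increments}
We measure the data in the norm
\[
\norm v_{Y^\sigma}:=\sup_KK^\sigma\|\Delta_Ke^{it\p_x^2}v\|_{L^\infty(\R\times\T)},
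\]
which controls $\norm v_{H^{\sigma'}}$ for $\sigma'<\sigma$. Let $\sigma$ and
$\gamma>0$ satisfy
\begin{equation}\label{param}
\gamma\geq8-4p,\qquad 2\kappa<\sigma<2(p+\gamma)-1,\qquad \sigma\notin2\N .
\end{equation}

\begin{defn}
Let $R\geq1$. A solution $u$ of \eqref{NLSN} is \emph{$R$-admissible} if
\[
\norm{u(0)}_{Y^\sigma}\le R,\qquad
\int_{-1/R}^{T+1/R}\!\!\int_\T|u|^{-\gamma}\,dx\,dt\le R,\qquad
\min_{\{0,T\}\times\T}|u|\geq\frac1R .
\]
\end{defn}

\begin{prop}\label{propE}
There is a constant $C=C(p,s,\kappa,\sigma,\gamma,T,R)$ such that, for all
$N\le\infty$, all $R$-admissible solutions $u$ of \eqref{NLSN} and all $K$,
\[
|E_K(u(T))-E_K(u(0))|\le C\big(K^{2s-2\sigma-2\kappa}+K^{2s-\sigma-2(p+\gamma)}\big).
\]
\end{prop}

\subsection{The wave emitted by the zeros}
A zero $z=(t,x)$ of a $C^1$ function $u$ is \emph{nondegenerate} if the differential
$Du(z):\R^2\to\C$ is invertible. Let $\cG_T$ be the set of $v\in H^{2+\kappa}$ such
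that $u=\Phi(\cdot)v$ has no zero on $\{0,T\}\times\T$ and only nondegenerate zeros
in $(0,T)\times\T$. By Lemma~\ref{cauchy}(d), this set is open in $H^{2+\kappa}$. For
$v\in\cG_T$ the zeros $z_j=(t_j,x_j)$ in $(0,T)\times\T$ are finite in number, and we
put
\begin{equation}\label{defd}
d_k:=\sum_je^{i\Theta(t_j)+i\varphi_k(z_j)}\,c\big(\p_tu(z_j),\p_xu(z_j)\big),
\end{equation}
where
\begin{equation}\label{defc}
c(a,b):=C_p\,F(b)\,\beta|\beta|^p,\qquad \beta:=\Im\frac ab,\qquad
C_p:=-2^{p+2}\pi\,\frac{\Gamma(\frac{p+3}2)}{\Gamma(\frac{1-p}2)} .
\end{equation}
Since $p$ is not an odd integer, $C_p\neq0$. Hence $c(a,b)\neq0$ at every
nondegenerate zero. Note also that $c(\lambda a,\lambda b)=\lambda c(a,b)$ when
$|\lambda|=1$.

\begin{prop}\label{propZ}
Let $v\in\cG_T$ belong to $Y^\sigma$ for all $\sigma<2p+3$, and let
$u=\Phi(\cdot)v$. Then, as $|k|\to\infty$,
\[
e^{ik^2T+i\Theta(T)}u_k(T)=v_k-\frac i{2\pi}\,\frac{d_k+o(1)}{|k|^{2p+4}}+\eps_k,
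\]
where $\sum_k\eps_ke^{ikx}\in H^{s_*+\eta}(\T)$ for some $\eta>0$.
\end{prop}

We prove both propositions in Section~\ref{sec:proofs} and assume them until then.

\section{Zeros of solutions with Gaussian initial data}\label{sec:zeros}

We first note that
\begin{equation}\label{Ybound}
\sup_{N\le\infty}\norm{\Pi_Nv}_{Y^\sigma}<\infty\quad\text{$\mu_s$-almost surely,
for all }\sigma<s-\tfrac12 .
\end{equation}
Indeed, $\Delta_Ke^{it\p_x^2}v$ is a trigonometric polynomial of degree $O(K^2)$ in
$t$ and $O(K)$ in $x$. Its values are Gaussian with variance $O(K^{1-2s})$.
Bernstein's inequality from $L^q(\T^2)$ to $L^\infty(\T^2)$ shows that its supremum
has expectation $O_q(K^{\frac12-s+\frac3q})$ for every $q<\infty$. The projector
$\Pi_N$ costs at most a factor $O(\log 2K)$ on this block, and \eqref{Ybound}
follows.

To study the zeros without knowing quasi-invariance, we vary a single high Fourier
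mode of the datum.

\begin{lem}\label{perturb}
Let $v^*\in H^1$, let $\Theta^*$ be the phase of $u^*=\Phi(\cdot)v^*$, let $I\ni0$ be
a compact interval, and let $\eta>0$. There are an integer $k_0$ and a neighborhood
$U$ of $v^*$ in $H^1$ with the following property. For every $k\geq k_0$ there is
$N_0\in\N$ such that, if $N_0\le N\le\infty$, $a\in\C$, and $v$ and
$v'=v+ae^{ikx}$ belong to $U$, then
\[
\big|\Phi_N(t)v'(x)-\Phi_N(t)v(x)-ae^{-i\Theta^*(t)-i\varphi_k(t,x)}\big|\le\eta|a|
\qquad\text{on }I\times\T .
\]
\end{lem}

\begin{proof}
We work in the algebra $\cA$ with norm $\sum_m|w_m|$. It contains $H^\kappa$, and
$\Pi_N$ and $e^{it\p_x^2}$ have norm one on it. Take $N\geq k$ and set
\[
u=\Phi_N(\cdot)v,\quad g=\Phi_N(\cdot)v'-u,\quad g^*=ae^{-i\Theta^*-i\varphi_k},\quad
A=\int_0^1F'(u+\lambda g)\,d\lambda .
\]
Let $V^*,W^*$ be the coefficients of $F'(u^*)$. Then $g-g^*$ vanishes at $t=0$ and
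\[
(i\p_t+\p_x^2)(g-g^*)=\Pi_N\Big[A(g-g^*)+\big(A-F'(u^*)\big)g^*
+(V^*-V^*_0)g^*+W^*\overline{g^*}\Big].
\]
By Lemma~\ref{cauchy}(a), $A$ is bounded in $L^\infty(I;H^{\kappa'})$ for some
$\kappa'>\kappa$. By Lemma~\ref{cauchy}(b), $A-F'(u^*)$ is uniformly small if $U$ is
small and $N$ is large. By interpolation, it is then small in $L^\infty(I;\cA)$. The
Duhamel integral of the last two terms has $\cA$-norm at most $|a|$ times
\[
\sum_{m\neq0}\sup_{t\in I}\Big|\int_0^te^{im(2k+m)t'}e^{-i\Theta^*}V^*_m\,dt'\Big|
+\sum_m\sup_{t\in I}\Big|\int_0^te^{i((m-k)^2+k^2)t'}e^{i\Theta^*}W^*_m\,dt'\Big| .
\]
Each summand tends to $0$ as $k\to\infty$, by the Riemann-Lebesgue lemma. The sums do
as well, by dominated convergence, because $V^*,W^*\in L^1(I;\cA)$. Gronwall's
inequality in $\cA$ concludes the proof.
\end{proof}

\begin{lem}\label{smallball}
For every $v^*\in H^1$ there are a neighborhood $U$ of $v^*$ in $H^1$ and constants
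$N_0,C$ such that, for $N_0\le N\le\infty$, $(t,x)\in[-1,T+1]\times\T$ and
$\delta>0$,
\begin{equation}\label{sb}
\mu_s\{v\in U:\ |\Phi_N(t)v(x)|\le\delta\}\le C\delta^2 .
\end{equation}
If $\sigma<s-\frac12$ and $\gamma<2$ satisfy \eqref{param}, then
\begin{equation}\label{adm}
\lim_{R\to\infty}\ \sup_{N_0\le N\le\infty}
\mu_s\{v\in U:\ \Phi_N(\cdot)v\text{ is not $R$-admissible}\}=0 .
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{perturb} with $\eta=\frac12$ and $k=k_0$. Once the other Fourier
coefficients of $v$ are fixed, the values of $v_k$ that realize the event in
\eqref{sb} form a set of diameter at most $4\delta$. Since $v_k$ is independent of
the other coefficients and has a bounded density, \eqref{sb} follows.

For \eqref{adm}, the first admissibility condition is handled by \eqref{Ybound}.
Since $\gamma<2$, \eqref{sb} shows that
$\one_U\int_{-1}^{T+1}\int_\T|\Phi_N(t)v|^{-\gamma}$ has bounded expectation.
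Markov's inequality then handles the second condition. For the third, restrict to
$\norm v_{H^{2\kappa}}\le R_1$, which costs little if $R_1$ is large. By
Lemma~\ref{cauchy}(c), $\Phi_N(t)v$ is then bounded in $C^\alpha(\T)$ for
$t\in\{0,T\}$, with $\alpha=2\kappa-\frac12>\frac12$. If its modulus is at most
$\delta$ somewhere, it is at most $2\delta$ at one of $O(\delta^{-1/\alpha})$ fixed
grid points. This has probability $O(\delta^{2-1/\alpha})$, which tends to $0$ with
$\delta$.
\end{proof}

Countably many of these neighborhoods $U$ cover $H^1$. The first assertion of the
next lemma is a variant of Bulinskaya's lemma (see \cite{AW}).

\begin{lem}\label{nondeg}
If $s\geq s_*$, then $\mu_s(\cG_T)=1$ and $0<\mu_s(\cZ_T)<1$.
\end{lem}

\begin{proof}
Almost surely $v\in H^{2+\kappa}$, so that $u=\Phi(\cdot)v$ is $C^1$. By \eqref{adm},
$u$ has almost surely no zero on $\{0,T\}\times\T$. By \eqref{sb} and Fatou's lemma,
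\[
\liminf_{\delta\to0}\ \delta^{-2}\,\big|\{z\in(0,T)\times\T:\ |u(z)|\le\delta\}\big|
<\infty\quad\text{almost surely.}
\]
Suppose that $u$ has a degenerate zero. For every $\Lambda>1$ and all small $\delta$,
the set $\{|u|\le\delta\}$ contains a rectangle with one side of length
$\Lambda\delta$ along the kernel of $Du$ and one side of length $c\delta$, where
$c>0$ does not depend on $\Lambda$. The lower limit is then infinite. Hence
$\mu_s(\cG_T)=1$.

The solution $e^{-it}$ never vanishes, so $\cN_T$ is a nonempty open set. The
solution equal to $1+2\cos x$ at time $T/2$ vanishes at
$(\frac T2,\frac{2\pi}3)$, where $\p_tu=i$ and $\p_xu=-\sqrt3$. This zero is
nondegenerate. By Lemma~\ref{cauchy}(d), $\cZ_T$ therefore contains a nonempty open
subset of $H^{2+\kappa}$. Both sets have positive measure.
\end{proof}

\section{Transport of Gaussian measures: the absolutely continuous part}\label{sec:ac}

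We prove Theorem~\ref{thm1} together with the statements about $\cN_t$ in
Theorem~\ref{thm2}. Put $A_t=H^1$ if $s<s_*$, and $A_t=\cN_t$ if $s\geq s_*$.

\subsection{Transport under the truncated flow}
For $N<\infty$, define
\[
D^N(v):=\norm{\Phi_N(T)v}_{H^s}^2-\norm{\Pi_Nv}_{H^s}^2=\sum_K\delta_K^N(v),\qquad
\delta_K^N(v):=E_K(\Phi_N(T)v)-E_K(\Pi_Nv).
\]
We define $\delta^\infty_K$ in the same way. Equation \eqref{NLSN} is a
finite-dimensional Hamiltonian system with a $C^1$ vector field, so its flow
preserves the Lebesgue measure. The law of $\Pi_Nv$ has density proportional to
$e^{-\norm{\cdot}_{H^s}^2}$. A change of variables gives, for every Borel $f\geq0$,
\begin{equation}\label{cov}
\int f(\Phi_N(T)v)\,e^{-D^N(v)}\,d\mu_s(v)=\int f(\Pi_Nv)\,d\mu_s(v).
\end{equation}

\begin{lem}\label{convD}
The series defining $D_T$ converges absolutely almost everywhere on $A_T$, and
$D^N\to D_T$ in measure on $A_T$.
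\end{lem}

\begin{proof}
Choose $\sigma\notin2\N$ and $\gamma\geq8-4p$, $\gamma>0$, such that
\[
\max(2\kappa,s-\kappa)<\sigma<s-\tfrac12,\qquad 2s-\sigma<2(p+\gamma).
\]
These conditions imply \eqref{param}. If $s<s_*$, that is $s+\frac12<2(p+2)$, we can
take $\gamma<2$ by choosing $\sigma$ close to $s-\frac12$; here we use $8-4p<2$. By
Proposition~\ref{propE}, there is $\eta>0$ such that
\begin{equation}\label{tail}
|\delta_K^N(v)|\le C_RK^{-\eta}\quad\text{whenever $\Phi_N(\cdot)v$ is
$R$-admissible.}
\end{equation}
By Lemma~\ref{cauchy}(b), $\delta_K^N(v)\to\delta^\infty_K(v)$ for every $K$ and
every $v\in H^1$.

If $s<s_*$, then \eqref{adm} and \eqref{tail} give both assertions on each
neighborhood $U$ of Lemma~\ref{smallball}, hence on $H^1$. Now let $s\geq s_*$ and
$v\in\cN_T$. By Lemma~\ref{cauchy}(b), $|\Phi_N(\cdot)v|$ is bounded below on a
neighborhood of $[0,T]\times\T$, uniformly for large $N\le\infty$. In view of
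\eqref{Ybound}, for almost every such $v$ these solutions are all $R$-admissible for
a single $R$. We conclude by dominated convergence.
\end{proof}

\subsection{Transport under the flow}
Let $f\geq0$ be bounded and continuous on $H^\kappa$. In \eqref{cov}, let
$N\to\infty$ along a subsequence for which $D^N\to D_T$ almost everywhere on $A_T$.
Fatou's lemma gives
\[
\int_{A_T}f(\Phi(T)v)\,e^{-D_T(v)}d\mu_s\le\int f\,d\mu_s .
\]
This is an inequality between two finite Borel measures, and the one on the left is
carried by $\Phi(T)A_T=A_{-T}$. Using also time reversal, we obtain, for $t=\pm T$
and all Borel $f\geq0$,
\begin{equation}\label{ineq}
\int_{A_t}f(\Phi(t)v)\,e^{-D_t(v)}d\mu_s\le\int_{A_{-t}}f\,d\mu_s .
\end{equation}
By \eqref{defD}, we have $D_t+D_{-t}\circ\Phi(t)=0$ everywhere. Hence \eqref{ineq} at
time $-t$, applied to the function $(f\circ\Phi(t))e^{-D_t}$, is the reverse of
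\eqref{ineq} at time $t$. So equality holds. Replacing $f$ by $fe^{-D_{-t}}$, we find
\[
\Phi(t)_\#(\one_{A_t}\mu_s)=\one_{A_{-t}}e^{-D_{-t}}\mu_s .
\]
This proves Theorem~\ref{thm1} and the first formula of Theorem~\ref{thm2}.

\section{Transport of Gaussian measures: the singular part}\label{sec:sing}

In this section $s\geq s_*$. By Lemma~\ref{nondeg} and \eqref{Ybound},
Proposition~\ref{propZ} applies to almost every $v$.

We cover $\cG_T\cap\cZ_T$ by countably many bounded open sets
$U\subset H^{2+\kappa}$ of the following kind. There are $J\geq1$ disjoint discs in
$(0,T)\times\T$ such that, for all $v\in U$, the solution $u$ is bi-Lipschitz on each
disc with a uniform constant, has one zero $z_j(v)$ in the $j$-th disc, and has no
other zero in $[0,T]\times\T$. Such sets exist by Lemma~\ref{cauchy}(d) and the
inverse function theorem. We lift the discs to $\R^2$. If $v,v'\in U$ have solutions
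$u,u'$, then Lemma~\ref{cauchy}(b) gives
\begin{equation}\label{lipz}
|z_j(v)-z_j(v')|\lesssim|u(z_j(v'))|\le\norm{u-u'}_{L^\infty([0,T]\times\T)}
\lesssim\norm{v-v'}_{H^\kappa}.
\end{equation}
We fix one such set $U$.

\subsection{Absence of cancellation}
The waves emitted by two zeros could interfere if the zeros differ by a rational
vector. We show that, almost surely, such interference can only be constructive.

\begin{lem}\label{nocancel}
For almost every $v\in U$, the limit
$\ell(v):=\lim_{n\to\infty}\frac1n\sum_{k=1}^nd_ke^{-i\varphi_k(z_1)}$ exists and is
not zero.
\end{lem}

\begin{proof}
If $z_j-z_1\notin(2\pi\Q)^2$, the Ces\`aro means of
$e^{i\varphi_k(z_j)-i\varphi_k(z_1)}$ tend to $0$, by Weyl's equidistribution theorem
for polynomials. It therefore suffices to prove the following claim. For fixed $j$
and $q\in(2\pi\Q)^2$, and for almost every $v$ in
$B:=\{v\in U:\ z_j(v)-z_1(v)=q\}$, the real-linear maps
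\[
M_{m,k}:=e^{i\Theta(t_m)+i\varphi_k(z_m)}Du(z_m),\qquad m\in\{1,j\},
\]
satisfy $M_{1,k}=M_{j,k}$ for all $k$. Indeed, since
$c(\lambda a,\lambda b)=\lambda c(a,b)$ for $|\lambda|=1$, the terms of index $1$ and
$j$ in \eqref{defd} are then equal. It follows that $\ell(v)$ is a positive integer
multiple of $e^{i\Theta(t_1)}c(\p_tu(z_1),\p_xu(z_1))\ne0$.

By Fubini's theorem and the Lebesgue density theorem, almost every $v\in B$ has the
property that, for every $k$, the origin is a density point of
$B_k:=\{a\in\C:\ v+ae^{ikx}\in B\}$. Fix such a $v$, let $\eta>0$, and take
$k\geq k_0$, with $k_0$ given by Lemma~\ref{perturb} for $v^*=v$. For $a\in B_k$, the
zeros of index $1$ and $j$ are displaced by the same vector $\zeta$ when $v$ is
replaced by $v+ae^{ikx}$. By \eqref{lipz}, $\zeta=O(|a|)$. Evaluating the perturbed
solution at $z_m+\zeta$ and using Lemma~\ref{perturb}, we get
\[
|M_{m,k}\zeta+a|\le\eta|a|+o(|a|)\qquad\text{as }a\to0\text{ in }B_k,
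\quad m\in\{1,j\}.
\]
Thus $|(M_{1,k}^{-1}-M_{j,k}^{-1})a|\le C\eta|a|+o(|a|)$, where $C$ depends only on
$v$. The set $B_k$ accumulates at $0$ in every direction, so
$\|M_{1,k}^{-1}-M_{j,k}^{-1}\|\le C\eta$ for $k\geq k_0$. This norm therefore tends
to $0$ as $k\to+\infty$. It depends on $k$ only through $e^{i\varphi_k(q)}$, which is
periodic in $k$. Hence it vanishes for all $k$.
\end{proof}

\subsection{Detection of the emitted wave}
For functions $\tau,\xi:H^\kappa\to\R$, define
\[
S_n^{\tau,\xi}(v):=\frac1{\log n}\sum_{k=1}^nk^{2p+3}\,v_k\,
e^{-i\varphi_k(\tau(v),\xi(v))}.
\]

\begin{lem}\label{stat}
If $\tau$ and $\xi$ are Lipschitz, then $S_n^{\tau,\xi}\to0$ $\mu_s$-almost surely.
\end{lem}

\begin{proof}
Write $v_k=\jb k^{-s}g_k$, and note that $k^{2p+3}\jb k^{-s}\le k^{-1/2}$. In the
$k$-th term, replace $\tau(v),\xi(v)$ by $\tau(\Pi_{k-1}v),\xi(\Pi_{k-1}v)$. This
changes the sum by at most
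\[
C\sum_{k\ge1}k^{3/2}|g_k|\norm{v-\Pi_{k-1}v}_{H^\kappa},
\]
whose expectation is $O(\sum_kk^{2+\kappa-s})<\infty$. The new sum is a martingale
for the filtration $\sigma(g_m:|m|\le k)$, and its $k$-th increment has variance at
most $1/k$. Since $\sum_{k\geq2}1/(k\log^2k)<\infty$, the $L^2$ martingale
convergence theorem and Kronecker's lemma show that it is almost surely $o(\log n)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm2}]
By \eqref{lipz}, the functions $t_1,x_1$ are Lipschitz on $U$ for the $H^\kappa$
norm. By Lemma~\ref{cauchy}(b), so are $t_1\circ\Phi(-T)-T$ and $x_1\circ\Phi(-T)$ on
$\Phi(T)U$. A real Lipschitz function on a subset of a metric space extends to a
Lipschitz function on the whole space. Let $(\tau,\xi)$ and $(\tau',\xi')$ be such
extensions to $H^\kappa$ of these two pairs.

Multiply the expansion of Proposition~\ref{propZ} by $k^{2p+3}e^{-i\varphi_k(z_1)}$
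and sum over $1\le k\le n$. Since $2p+3=s_*-\frac12$, the Cauchy-Schwarz inequality
gives $\sum_{k\ge1}k^{2p+3}|\eps_k|<\infty$. Ces\`aro convergence implies convergence
of the logarithmic means. By Lemmas~\ref{nocancel} and~\ref{stat}, for almost every
$v\in U$,
\begin{equation}\label{limit}
e^{i\Theta(T)}S_n^{\tau',\xi'}(\Phi(T)v)
=S_n^{\tau,\xi}(v)-\frac i{2\pi}\ell(v)+o(1)\longrightarrow-\frac i{2\pi}\ell(v)\neq0 .
\end{equation}
Hence $\Phi(T)_\#(\one_U\mu_s)$ is carried by the set where $S_n^{\tau',\xi'}$ does
not tend to $0$. This set is $\mu_s$-null, by Lemma~\ref{stat}. Countably many sets
$U$ cover $\cZ_T$ up to a null set, so $\Phi(T)_\#(\one_{\cZ_T}\mu_s)\perp\mu_s$. The
bounds on $\mu_s(\cZ_T)$ were proved in Lemma~\ref{nondeg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
On $\cN_T$, the statement follows from the absolute continuity in
Theorem~\ref{thm2}. Since $s-\frac12>s_*$, almost every $v$ lies in $H^{s_*}$. As
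$(d_k)$ is bounded, Proposition~\ref{propZ} gives $\Phi(T)v\in H^\sigma$ for all
$\sigma<s_*$. Finally, if $w\in H^{s_*}$, then
$S_n^{\tau',\xi'}(w)=O((\log n)^{-1/2})$ by the Cauchy-Schwarz inequality. So
\eqref{limit} shows that $\Phi(T)v\notin H^{s_*}$ for almost every $v\in\cZ_T$.
\end{proof}

\section{Tools for the energy estimates}\label{sec:tools}

From now on $u$ is an $R$-admissible solution of \eqref{NLSN}, and
$I_0=[-\frac1R,T+\frac1R]$. The letters $I,I'$ denote compact subintervals of $I_0$
whose interiors contain $[0,T]$. We write $I'\Subset I$ if $I'$ lies in the interior
of $I$. Implicit constants may depend on these intervals and on the parameters in
Proposition~\ref{propE}. They do not depend on $u$, on $N$ or on the frequency
scales.

Fix an even real Schwartz function $\chi$ such that $\hat\chi=1$ on $[-1,1]$ and
$\hat\chi=0$ outside $[-2,2]$. It has integral $1$, and all its moments of positive
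order vanish. Let $P_{\le L}$ be the convolution \emph{in time} with
$\chi_L=L\chi(L\,\cdot)$, and let $P_{>L}=\mathrm{Id}-P_{\le L}$. By
Lemma~\ref{cauchy}(a), $u$ and $F(u)$ are bounded in $L^\infty(\R;H^1)$, and $F'(u)$
is bounded in $L^\infty(\R;H^\kappa)$. Therefore, when a convolution at time scale
$L^{-1}$ is evaluated on $I'\Subset I$, the times outside $I$ contribute
$O(L^{-m})$ for every $m$. We omit these contributions.

For $\rho\in[\frac\kappa2,\frac\sigma2]\setminus\N$, we say that
\emph{$(H_\rho)$ holds on $I$} if
\[
\sup_{x\in\T}\norm{u(\cdot,x)}_{C^\rho(I)}\lesssim1 .
\]

\subsection{First bounds on the solution and on the coefficients}
Set $\varpi(w)=1+|w|^{p-2}$. For bounded $w,\zeta\in\C$, we have
\begin{equation}\label{Fprime}
|F'(w+\zeta)-F'(w)|\lesssim|\zeta|\,\varpi(w).
\end{equation}
This is clear if $p\geq2$. If $p<2$, it follows from the mean value theorem when
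$|\zeta|\le|w|/2$, and from $|\zeta|^{p-1}\lesssim|\zeta||w|^{p-2}$ otherwise. Since
$\gamma\geq4(2-p)$, admissibility gives
\begin{equation}\label{weight}
\norm{\varpi(u)}_{L^4(I_0\times\T)}\lesssim1 .
\end{equation}

\begin{lem}\label{coef}
$(H_{\kappa/2})$ holds on $I_0$. Moreover, for $\lambda\geq1$,
\begin{equation}\label{Vreg}
\norm{P_{>\lambda}F'(u)}_{L^2(I_0\times\T)}
+\lambda^{-1}\norm{\p_tP_{\le\lambda}F'(u)}_{L^2(I_0\times\T)}\lesssim\lambda^{-\kappa}.
\end{equation}
\end{lem}

\begin{proof}
We work on the time interval $[-2,T+2]$, where $u$ and $F(u)$ are bounded in
$H^{2\kappa}$ by Lemma~\ref{cauchy}(c). Bernstein's inequality gives
$\norm{\Delta_Ku}_{L^\infty_{t,x}}\lesssim K^{\frac12-2\kappa}\le K^{-\kappa}$.
Duhamel's formula and Zygmund's inequality
$\|e^{it\p_x^2}f\|_{L^4(\T^2)}\lesssim\norm f_{L^2}$ (see \cite{Zy}) give
$\norm{\Delta_Ku}_{L^4_{t,x}}\lesssim K^{-2\kappa}$. By the equation,
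$\p_t\Delta_Ku$ obeys the same bounds multiplied by $K^2$. Summing over $K$ with the
factor $\min(1,|h|K^2)$, we obtain, for $|h|\le1$,
\[
\norm{u(\cdot+h)-u}_{L^\infty(I_0\times\T)}\lesssim|h|^{\kappa/2},\qquad
\norm{u(\cdot+h)-u}_{L^4(I_0\times\T)}\lesssim|h|^\kappa,
\]
where the translation is in time. The first bound is $(H_{\kappa/2})$. The second,
with \eqref{Fprime} and \eqref{weight}, gives
$\norm{F'(u(\cdot+h))-F'(u)}_{L^2(I_0\times\T)}\lesssim|h|^\kappa$. This also holds
for $|h|>1$, since $F'(u)$ is bounded. Integrating against $\chi_\lambda(h)$ and
$\chi_\lambda'(h)$ gives \eqref{Vreg}.
\end{proof}

\subsection{Linearization in time}
We fix an integer $n>p+\gamma+2$.

\begin{lem}\label{para}
Assume $(H_\rho)$ on $I$, and let $I'\Subset I$ and $L\geq1$. On $I'\times\T$, the
function $y=P_{>L}u$ satisfies $|y|\lesssim L^{-\rho}$ and
\[
P_{>L}F(u)=F'(u)y+r_1+r_2,
\]
where
\begin{equation}\label{rbounds}
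|r_1|\lesssim L^{-n}(L^{-1}+|u|)^{p-n},\qquad
\norm{r_1}_{L^1_{t,x}}\lesssim L^{-p-\gamma},\qquad
\norm{r_2}_{L^2_{t,x}}\lesssim L^{-\rho-\min(\rho,1)} .
\end{equation}
\end{lem}

\begin{proof}
The bound on $y$ follows from Taylor's formula and the vanishing moments of $\chi$.
The second bound in \eqref{rbounds} follows from the first one, because
$L^{-n}(L^{-1}+|u|)^{p-n}\le L^{-p-\gamma}|u|^{-\gamma}$.

Let $h_0>0$ be such that $I'+[-h_0,h_0]\subset I$. Fix $(t,x)\in I'\times\T$, and put
$w=u(t,x)$ and $B(w,\zeta)=F(w+\zeta)-F(w)-F'(w)\zeta$. Then
\begin{equation}\label{rem}
\big(P_{>L}F(u)-F'(u)y\big)(t,x)=-\int\chi_L(h)\,B\big(w,u(t-h,x)-w\big)\,dh .
\end{equation}
The region $|h|>h_0$ is negligible and goes into $r_2$. By \eqref{Fprime},
$|B(w,\zeta)|\lesssim|\zeta|^2\varpi(w)$. If $\rho<1$, then \eqref{rem} is
$O(L^{-2\rho}\varpi(w))$. In this case we take $r_1=0$ and use \eqref{weight}.

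If $\rho>1$, write $u(t-h,x)-w=q(h)+O(|h|^\rho)$, where $q$ is the Taylor polynomial
of degree $\lfloor\rho\rfloor$. It has bounded coefficients and $q(0)=0$. Define
\begin{equation}\label{defr1}
r_1(t,x):=-\int_{|h|\le h_0}\chi_L(h)\,b(h)\,dh,\qquad b(h):=B(w,q(h)).
\end{equation}
By \eqref{Fprime}, $B(w,u(t-h,x)-w)-b(h)=O(|h|^{\rho+1}\varpi(w))$. With
\eqref{weight}, this gives the bound on $r_2$.

It remains to bound $r_1$ pointwise. We have $|b(h)|\lesssim(|w|+|h|)^p$, so
$|r_1|\lesssim(|w|+L^{-1})^p$. This suffices if $|w|\le L^{-1}$. Otherwise, take a
small constant $c>0$ such that $c|w|\le h_0$ and $|q(h)|\le|w|/2$ for $|h|\le c|w|$.
On this range $b$ is smooth, and $|b^{(j)}|\lesssim|w|^{p-j}$ for $j\le n$ by the
chain rule, since $w$ is bounded. Let $\tilde b$ be the Taylor polynomial of $b$ at
$0$ of degree $n-1$. Then
\[
|b(h)-\tilde b(h)|\lesssim|h|^n|w|^{p-n}\qquad\text{for }|h|\le c|w| .
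\]
For $|h|\geq c|w|$, the polynomial $\tilde b(h)$ is itself $O(|h|^n|w|^{p-n})$. So is
$b(h)$ when $c|w|\le|h|\le h_0$, because $n>p$. Since
$\int\chi_L\tilde b=\tilde b(0)=0$, we conclude that
$|r_1|\lesssim L^{-n}|w|^{p-n}$.
\end{proof}

\subsection{The initial and final times}
For large dyadic $K$, we set
\begin{equation}\label{LK}
L=K^2/64,\qquad \mathcal B_K=\{k:\ K/2\le|k|\le2K\}.
\end{equation}
At times when $u$ does not vanish, the space frequencies $\mathcal B_K$ of $u$ are
essentially carried by $P_{>L}u$.

\begin{lem}\label{ends}
Assume $(H_\rho)$ on $I$, and let $t_*\in\{0,T\}$. Then
\[
\norm{(P_{\le L}u)_k(t_*)}_{\ell^2(\mathcal B_K)}\lesssim K^{-2\rho-\frac32}.
\]
\end{lem}

\begin{proof}
For $k\in\mathcal B_K$ and $|\omega|\le2L$, we have $|k^2\pm\omega|\gtrsim K^2$. We
may therefore invert $i\p_t-k^2$ on the range of $P_{\le L}$. This gives, for every
$m$,
\begin{equation}\label{ell}
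|(P_{\le L}u)_k(t)|\lesssim K^{-2}\int L(1+L|t-t'|)^{-m}\,|F(u)_k(t')|\,dt' .
\end{equation}
By admissibility and $(H_\rho)$, we have $|u|\geq\frac1{2R}$ on $J\times\T$, where
$J\Subset I$ is an interval centered at $t_*$ of length $\gtrsim1$. There, $F(u)$
agrees with a fixed smooth function of $u$.

Suppose that $u$ is bounded in $L^\infty(J;H^\alpha)$ for some $\alpha\geq1$. Then so
is $F(u)$, and \eqref{ell} yields
\begin{equation}\label{ell2}
\norm{(P_{\le L}u)_k}_{\ell^2(\mathcal B_K)}\lesssim K^{-\alpha-2}
\end{equation}
on a smaller interval $J'$ centered at $t_*$. Since $|P_{>L}u|\lesssim K^{-2\rho}$,
it follows that $u$ is bounded in $L^\infty(J';H^{\alpha'})$ for all
$\alpha'<\min(\alpha+2,2\rho)$. Starting from $\alpha=1$, we reach
$\alpha=\max(1,2\rho-\frac12)$ in finitely many steps. Then \eqref{ell2} is the
desired bound.
\end{proof}

\section{Normal form reduction and proofs of the deterministic properties}
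\label{sec:proofs}

Assume $(H_\rho)$ on $I$, and let $I'\Subset I$. With $L$ as in \eqref{LK} and
$y=P_{>L}u=\Pi_Ny$, Lemma~\ref{para} gives the following equation on $I'\times\T$:
\begin{equation}\label{eqy}
i\p_ty+\p_x^2y=f,\qquad f:=\Pi_N\big(Vy+W\bar y+r_1+r_2\big),\qquad
|y|\lesssim K^{-2\rho}.
\end{equation}
We write $f=f^{(1)}+f^{(2)}$ with $f^{(1)}=\Pi_Nr_1$. Then
\begin{equation}\label{fbounds}
\int_{I'}\sup_k|f^{(1)}_k|\,dt\lesssim K^{-2(p+\gamma)}\le K^{-2\rho-1},\qquad
\|f^{(2)}\|_{L^1(I';L^2)}\lesssim K^{-2\rho}.
\end{equation}

\subsection{Normal form reduction for the Fourier coefficients}

\begin{lem}\label{duhamel}
For $t\in I'$ and $k\in\mathcal B_K$,
\[
e^{ik^2t+i\Theta(t)}y_k(t)=u_k(0)
-i\one_{|k|\le N}\int_0^te^{ik^2t'+i\Theta(t')}(r_1)_k(t')\,dt'+\eps_k(t),
\]
where $\sup_{t\in I'}\norm{\eps_k(t)}_{\ell^2(\mathcal B_K)}\lesssim K^{-2\rho-\kappa}$.
\end{lem}

\begin{proof}
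Both $y_k$ and $u_k(0)$ vanish for $|k|>N$. For $|k|\le N$, \eqref{eqy} reads
\[
i\p_t\big(e^{ik^2t+i\Theta}y_k\big)
=e^{ik^2t+i\Theta}\big[(V-V_0)y+W\bar y+r_1+r_2\big]_k .
\]
We integrate from $0$ to $t$. By Lemma~\ref{ends}, we may replace $y_k(0)$ by
$u_k(0)$. The term $r_2$ is acceptable by \eqref{rbounds}, since
$2\min(\rho,1)\geq\kappa$.

Split $V=V^\flat+V^\sharp$ with $V^\flat=P_{\le K}V$, and split $W$ likewise. By
\eqref{Vreg} with $\lambda=K$, the function
$(V^\sharp-V^\sharp_0)y+W^\sharp\bar y$ is $O(K^{-2\rho-\kappa})$ in $L^1(I';L^2)$.
What remains is
\[
\big[(V^\flat-V^\flat_0)y+W^\flat\bar y\big]_k=V^\flat_{2k}\,y_{-k}
+\sum_{l\neq\pm k}V^\flat_{k-l}\,y_l+\sum_lW^\flat_{k+l}\,\overline{y_l}.
\]
The first term is acceptable, because $V^\flat$ is bounded in $H^\kappa$ and so
$|V^\flat_{2k}|\lesssim K^{-\kappa}$. For the second, set
\[
\cT_k(a,g):=\sum_{l\neq\pm k}\frac{a_{k-l}\,g_l}{k^2-l^2}.
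\]
Since $\sum_{l\neq\pm k}(k^2-l^2)^{-2}\lesssim k^{-2}$, the Cauchy-Schwarz inequality
gives
\begin{equation}\label{Tbound}
\norm{\cT_k(a,g)}_{\ell^2(\mathcal B_K)}\lesssim\norm a_{L^2}
\min\Big(K^{-1}\norm g_{L^2},\ K^{-1/2}\sup_l|g_l|\Big).
\end{equation}
We have $i\p_t(e^{il^2t}y_l)=e^{il^2t}f_l$. Integrating the factor
$e^{i(k^2-l^2)t}$ by parts, we find
\begin{multline*}
i\int_0^te^{ik^2t'+i\Theta}\sum_{l\neq\pm k}V^\flat_{k-l}\,y_l\,dt'
=\Big[e^{ik^2t'+i\Theta}\,\cT_k(V^\flat,y)\Big]_0^t\\
-\int_0^te^{ik^2t'+i\Theta}\Big(\cT_k(\p_tV^\flat+iV_0V^\flat,y)
-i\cT_k(V^\flat,f)\Big)dt' .
\end{multline*}
By \eqref{Vreg}, \eqref{fbounds} and \eqref{Tbound}, the
$\ell^2(\mathcal B_K)$ norm of the right side is
\[
\lesssim K^{-1}K^{-2\rho}+K^{-1}K^{1-\kappa}K^{-2\rho}+K^{-1/2}K^{-2\rho-1}
\lesssim K^{-2\rho-\kappa}.
\]
The sum containing $W^\flat$ oscillates with frequency $k^2+l^2$. Since
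$\sum_l(k^2+l^2)^{-2}\lesssim k^{-2}$, the analogue of \eqref{Tbound} holds, and the
same integration by parts applies.
\end{proof}

\subsection{Regularity in time}

\begin{lem}\label{boot}
$(H_{\sigma/2})$ holds on some interval $I$ that depends only on the parameters.
\end{lem}

\begin{proof}
By Lemma~\ref{coef}, it suffices to show that $(H_\rho)$ on $I$ implies
$(H_{\rho'})$ on a smaller interval, for all non-integer $\rho'$ with
\[
\rho<\rho'\le\min\big(\tfrac\sigma2,\ \rho+\tfrac12(\kappa-\tfrac12)\big).
\]
For dyadic $\Lambda\geq1$, let $Q_\Lambda=P_{>\Lambda}-P_{>2\Lambda}$. Its symbol is
supported in $\Lambda\le|\omega|\le4\Lambda$. By the Littlewood-Paley description of
H\"older spaces, it is enough to prove that $|Q_\Lambda u|\lesssim\Lambda^{-\rho'}$
on a smaller interval, for large $\Lambda$. We write
$Q_\Lambda u=\sum_KQ_\Lambda\Delta_Ku$ and distinguish two cases.

\emph{Case 1: $K^2\le\Lambda/8$ or $K^2\geq32\Lambda$.} The frequencies involved
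satisfy $k^2\le\Lambda/2$ or $k^2\geq8\Lambda$. Hence
$|k^2\pm\omega|\gtrsim\Lambda+k^2$ for $\frac34\Lambda\le|\omega|\le5\Lambda$. As in
\eqref{ell},
\[
|(Q_\Lambda u)_k(t)|\lesssim\frac1{\Lambda+k^2}\int\Lambda(1+\Lambda|t-t'|)^{-m}
\norm{Q_\Lambda F(u)(t')}_{L^1(\T)}dt' .
\]
Apply Lemma~\ref{para} at the scales $\Lambda$ and $2\Lambda$. The three terms
$F'(u)y$, $r_1$ and $r_2$ contribute to this integral at most a constant times
$\Lambda^{-\rho}$, $\Lambda^{1-p-\gamma}$ and
$\Lambda^{\frac12-\rho-\frac\kappa2}$, respectively. Since
$\sum_k(\Lambda+k^2)^{-1}\lesssim\Lambda^{-1/2}$, the total contribution of Case 1 is
\[
\lesssim\Lambda^{-\rho-\frac12}+\Lambda^{\frac12-p-\gamma}+\Lambda^{-\rho-\frac\kappa2}
\lesssim\Lambda^{-\rho'} .
\]
Here we used $p+\gamma-\frac12>\frac\sigma2$, which is part of \eqref{param}.

\emph{Case 2: $\Lambda/8<K^2<32\Lambda$.} There are boundedly many such $K$. Since
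$2L<\Lambda$, we have $Q_\Lambda\Delta_Ku=Q_\Lambda\Delta_Ky$. In
Lemma~\ref{duhamel}, each integral involving $r_1$ is $O(K^{-2(p+\gamma)})$. Hence,
on $I'\times\T$,
\[
|\Delta_Ky|\lesssim|\Delta_Ke^{it\p_x^2}u(0)|+K^{1-2(p+\gamma)}
+K^{\frac12-2\rho-\kappa}\lesssim K^{-\sigma}+K^{\frac12-2\rho-\kappa}
\lesssim\Lambda^{-\rho'} .
\]
The same bound holds for $Q_\Lambda\Delta_Ky$ on a smaller interval.
\end{proof}

From now on we take $\rho=\sigma/2$, so that $|y|\lesssim K^{-\sigma}$ in
\eqref{eqy}.

\subsection{The modified energy}

\begin{proof}[Proof of Proposition~\ref{propE}]
Bounded values of $K$ are covered by the $H^1$ bound, so let $K$ be large. By
Lemma~\ref{ends}, at $t=0$ and $t=T$ we have
\[
|E_K(u)-E_K(y)|\lesssim K^{2s-2\sigma-\frac32}\le K^{2s-2\sigma-2\kappa}.
\]
It therefore suffices to bound the increment of $E_K(y)$.

Write $m(k):=\psi_K(k)\jb k^{2s}=K^{2s}M(k^2/K^2)$. The function $M$ is supported in
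$[\frac14,4]$, and its derivatives are bounded uniformly in $K$. In particular,
$\norm{m(D)y}_{L^\infty_x}\lesssim K^{2s-\sigma}$. Since $y=\Pi_Ny$, \eqref{eqy}
gives
\begin{equation}\label{dE}
\frac d{dt}E_K(y)=2\Im\sum_km(k)\big[Vy+W\bar y+r_1+r_2\big]_k\,\overline{y_k}.
\end{equation}
This time we split $V=V^\flat+V^\sharp$ with $V^\flat=P_{\le K^2}V$, and $W$
likewise. Pair $m(D)y\in L^\infty$ with the other factor in $L^1$. By \eqref{Vreg},
\eqref{rbounds} and $\min(\rho,1)>\kappa$, the terms containing
$V^\sharp,W^\sharp,r_1,r_2$ contribute
\begin{equation}\label{goal}
O\big(K^{2s-2\sigma-2\kappa}+K^{2s-\sigma-2(p+\gamma)}\big)
\end{equation}
to the integral of \eqref{dE} over $[0,T]$. As $V^\flat$ is real, the remaining terms
equal
\begin{equation}\label{main}
\Im\sum_{k,l}\big(m(k)-m(l)\big)V^\flat_{k-l}\,y_l\overline{y_k}
+2\Im\sum_{k,l}m(k)\,W^\flat_{k+l}\,\overline{y_l}\,\overline{y_k}.
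\end{equation}

Introduce the multipliers
\[
\Psi_1(k,l)=\frac{m(k)-m(l)}{k^2-l^2},\qquad \Psi_2(k,l)=\frac{m(k)}{k^2+l^2}.
\]
We extend $\Psi_1$ to $k^2=l^2$ by means of the formula
\[
\frac{M(\xi^2)-M(\xi'^2)}{\xi^2-\xi'^2}
=\int_0^1M'\big(\lambda\xi^2+(1-\lambda)\xi'^2\big)\,d\lambda .
\]
Each $\Psi_j$ has the form $K^{2s-2}G_j(k/K,l/K)$. The function $G_j$ is smooth on
$\R^2$ and vanishes when both variables exceed $2$ in modulus. It is
$O((1+|\xi|+|\xi'|)^{-2})$, together with its derivatives, uniformly in $K$. Thus
$G_j$ is bounded in $H^2(\R^2)$, so its Fourier transform is bounded in $L^1(\R^2)$.
Writing $G_j$ as a superposition of exponentials, we get
\begin{equation}\label{tri1}
\Big|\sum_{k,l}\Psi_1(k,l)\,a_{k-l}\,g_l\,\overline{h_k}\Big|\lesssim K^{2s-2}
\norm a_{L^{q_1}}\norm g_{L^{q_2}}\norm h_{L^{q_3}},\qquad
\tfrac1{q_1}+\tfrac1{q_2}+\tfrac1{q_3}=1 .
\end{equation}
Moreover $\norm{\Psi_j}_{\ell^2(\Z^2)}\lesssim K^{2s-1}$. By the Cauchy-Schwarz
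inequality, the same sum is also
\begin{equation}\label{tri2}
\lesssim K^{2s-1}\norm a_{L^2}\norm h_{L^2}\sup_l|g_l|,
\end{equation}
and the roles of $g$ and $h$ may be exchanged. The same bounds hold for
$\sum\Psi_2(k,l)\,a_{k+l}\,\overline{g_l}\,\overline{h_k}$.

We now define the energy correction
\[
\mathcal R_K:=\Re\sum_{k,l}\Psi_1(k,l)\,V^\flat_{k-l}\,y_l\overline{y_k}
+2\Re\sum_{k,l}\Psi_2(k,l)\,W^\flat_{k+l}\,\overline{y_l}\,\overline{y_k}.
\]
By \eqref{tri1}, $|\mathcal R_K|\lesssim K^{2s-2-2\sigma}$ on $[0,T]$. Differentiate
$\mathcal R_K$ using $\p_ty_k=-ik^2y_k-if_k$. The terms coming from $-ik^2y_k$ cancel
\eqref{main} exactly. After integration over $[0,T]$, the other terms are bounded as
follows.
\begin{itemize}
\item If the derivative falls on $V^\flat$ or $W^\flat$, we use \eqref{tri1} with
$(q_1,q_2,q_3)=(1,\infty,\infty)$ and \eqref{Vreg} with $\lambda=K^2$. We get
$O(K^{2s-2}K^{2-2\kappa}K^{-2\sigma})$.
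\item If one factor $y$ is replaced by $f^{(2)}$, we use \eqref{tri1} with
$(\infty,2,2)$ and \eqref{fbounds}. We get $O(K^{2s-2-2\sigma})$.
\item If one factor $y$ is replaced by $f^{(1)}$, we use \eqref{tri2} and
\eqref{fbounds}. We get $O(K^{2s-1-\sigma-2(p+\gamma)})$.
\end{itemize}
Hence the increment of the modified energy $E_K(y)+\mathcal R_K$ is bounded by
\eqref{goal}, and so is that of $E_K(y)$.
\end{proof}

\subsection{The contribution of a nondegenerate zero}

\begin{proof}[Proof of Proposition~\ref{propZ}]
Choose $\sigma\in(s_*-\kappa,2p+3)\setminus2\N$, which is possible since
$\kappa>\frac12$. Then choose $\gamma<2$ so close to $2$ that \eqref{param} holds. If
there are zeros, nondegeneracy gives
\begin{equation}\label{dist}
|u(z)|\gtrsim\min_j|z-z_j|
\end{equation}
on a neighborhood of $[0,T]\times\T$. If there are none, $|u|$ is bounded below
there. In both cases $u$ is $R$-admissible for some $R$, because $\gamma<2$.

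For large $|k|$, let $K$ be the dyadic number with $K\le|k|<2K$.
Lemmas~\ref{duhamel}, \ref{boot} and~\ref{ends} give
\[
e^{ik^2T+i\Theta(T)}u_k(T)=v_k-\frac i{2\pi}\mathcal I_k+\eps_k,\qquad
\mathcal I_k:=\int_0^T\!\!\int_\T e^{i\varphi_k+i\Theta}\,r_1\,dx\,dt,
\]
where $(\eps_k)$ has $\ell^2$ norm $O(K^{-\sigma-\kappa})$ on each block. Since
$\sigma+\kappa>s_*$, the errors $\eps_k$ are as claimed. It remains to show that
\begin{equation}\label{Ik}
\mathcal I_k=|k|^{-2p-4}(d_k+o(1)).
\end{equation}

Outside fixed small discs centered at the $z_j$, we have
$r_1=O(L^{-n})=o(L^{-p-2})$, by \eqref{rbounds}. Consider the disc centered at $z_j$.
Set $a=\p_tu(z_j)$, $b=\p_xu(z_j)$ and $(t,x)=z_j+(\tau,\xi)/L$. By \eqref{rbounds}
and \eqref{dist},
\[
|L^pr_1|\lesssim(1+|\tau|+|\xi|)^{p-n},
\]
and the right side is integrable on $\R^2$. Since $\rho>1$, the function $r_1$ is
given by \eqref{defr1}. As $u$ is $C^1$, we have $Lu(t,x)\to a\tau+b\xi$ and
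$Lq(h/L)\to-ah$ as $L\to\infty$, for fixed $\tau,\xi,h$. The function $B$ is
continuous and homogeneous of degree $p$. By dominated convergence in $h$,
\[
L^pr_1\longrightarrow-\int\chi(h)B(a\tau+b\xi,-ah)\,dh
=P_{>1}\big[F(a\tau+b\xi)\big]=:G(\tau,\xi),
\]
where $P_{>1}$ acts in $\tau$. The domination above shows that this convergence also
holds in $L^1(\R^2)$.

Put $\omega=k^2/L\in[64,256]$. Then
$\varphi_k(t,x)=\varphi_k(z_j)+\omega\tau-k\xi/L$, and $|k|/L\to0$. Therefore the
disc contributes to $\mathcal I_k$ the quantity
\begin{equation}\label{disc}
L^{-p-2}\Big(e^{i\Theta(t_j)+i\varphi_k(z_j)}
\iint_{\R^2}e^{i\omega\tau}G(\tau,\xi)\,d\tau\,d\xi+o(1)\Big).
\end{equation}

Since $\omega>2$, the integral in \eqref{disc} is the value at $(-\omega,0)$ of the
Fourier transform of the tempered distribution $F(a\tau+b\xi)$. This transform is
smooth away from the origin, and we compute it. Identify $\C$ with $\R^2$. Away from
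$\zeta=0$, the Fourier transform $\int e^{-i\zeta\cdot w}|w|^{p+1}dw$ equals
\[
2^{p+3}\pi\,\frac{\Gamma(\frac{p+3}2)}{\Gamma(-\frac{p+1}2)}\,|\zeta|^{-p-3}
\]
(see \cite{GS}). As $F(w)=\frac2{p+1}\p_{\bar w}|w|^{p+1}$, it follows that
$\hat F(\zeta)=iC_p\,\zeta|\zeta|^{-p-3}$, with $C_p$ as in \eqref{defc}. Now
$F(a\tau+b\xi)=F(b)F(w)$ with $w=\xi+\frac ab\tau$. With $\beta=\Im\frac ab$, we have
$\Im w=\beta\tau$ and $dw=|\beta|\,d\tau\,d\xi$. Hence
\[
\iint_{\R^2}e^{i\omega\tau}G\,d\tau\,d\xi
=\frac{F(b)}{|\beta|}\,\hat F\Big(-\frac{i\omega}\beta\Big)=c(a,b)\,\omega^{-p-2}.
\]
Since $L\omega=k^2$, summing \eqref{disc} over $j$ gives \eqref{Ik}.
\end{proof}

\appendix
\section{Construction and properties of the flow and of the truncated flow}\label{app}

Local existence and uniqueness for \eqref{NLSN} in $H^1(\T)$ are classical. One uses
a contraction in a ball of $L^\infty_tH^1$ equipped with the $L^\infty_tL^2$ distance
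(see \cite{Kato,Caz}). The mass and $H$ are conserved, so the solutions are global
and bounded in $H^1$, uniformly in $N$. Below, constants depend on this bound and on
$I$.

\begin{proof}[Proof of Lemma~\ref{cauchy}]
(a) The function $F'$ is locally H\"older continuous with exponent
$\alpha=\min(p-1,1)$. For $w$ in a bounded set of $H^1$, we therefore have
\[
\norm{F'(w(\cdot+h))-F'(w)}_{L^2}\lesssim\norm{w(\cdot+h)-w}_{L^2}^\alpha
\lesssim|h|^\alpha .
\]
This bounds $F'(w)$ in $H^{\kappa'}$ for all $\kappa'<\alpha$.

(b) The space $H^\kappa$ is an algebra, and
$F(w')-F(w)=\int_0^1F'(w+\lambda(w'-w))\,d\lambda\,(w'-w)$. By (a),
$\norm{F(w')-F(w)}_{H^\kappa}\lesssim\norm{w'-w}_{H^\kappa}$. Gronwall's inequality
gives the Lipschitz bound. It also gives, for $I\ni0$,
\[
\sup_I\norm{\Phi_N(t)v-\Phi(t)v}_{H^\kappa}\lesssim\norm{(1-\Pi_N)v}_{H^\kappa}
+\int_I\norm{(1-\Pi_N)F(\Phi(t)v)}_{H^\kappa}dt .
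\]
The right side tends to $0$, because $v$ and $F(\Phi(t)v)$ are bounded in $H^1$.

(c) We have $\p_xF(w)=F'(w)\p_xw$. Since $0<2\kappa-1<\kappa$ and $\kappa>\frac12$,
multiplication by a function in $H^\kappa$ is bounded on $H^{2\kappa-1}$. Thus
$\norm{F(w)}_{H^{2\kappa}}\lesssim\norm w_{H^{2\kappa}}$. Gronwall's inequality
proves the bound for $N<\infty$. The case $N=\infty$ follows from (b) by weak
compactness.

(d) Let $v$ lie in a bounded set of $H^{2+\kappa}$, and let $N<\infty$. The function
$g=\p_tu$ solves $i\p_tg+\p_x^2g=\Pi_N(F'(u)g)$, and $g(0)$ is bounded in $H^\kappa$.
By (a) and Gronwall's inequality, $g$ is bounded in $L^\infty(I;H^\kappa)$. So is
$\p_x^2u=-ig+\Pi_NF(u)$. Letting $N\to\infty$, we see that $\Phi(t)v$ is bounded in
$H^{2+\kappa}$ for $t\in I$. By interpolation with (b), the map
$v\mapsto\Phi(\cdot)v$ is continuous from $H^{2+\kappa}$ to $C(I;H^{2+\kappa''})$ for
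$\frac12<\kappa''<\kappa$. The space $H^{2+\kappa''}$ embeds in $C^2(\T)$, and
$\p_tu=i\p_x^2u-iF(u)$. The continuity into $C^1(I\times\T)$ follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} {\sc J.-M. Aza\"is and M. Wschebor}, {\em Level Sets and Extrema of
Random Processes and Fields}, Wiley, 2009.

\bibitem{Bony} {\sc J.-M. Bony}, {\em Calcul symbolique et propagation des
singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires},
Ann. Sci. \'Ecole Norm. Sup. (4), 14 (1981), pp.~209--246.

\bibitem{Bo94} {\sc J. Bourgain}, {\em Periodic nonlinear Schr\"odinger equation and
invariant measures}, Comm. Math. Phys., 166 (1994), pp.~1--26.

\bibitem{BT} {\sc N. Burq and L. Thomann}, {\em Almost sure scattering for the one
dimensional nonlinear Schr\"odinger equation}, Mem. Amer. Math. Soc., 296 (2024).

\bibitem{Caz} {\sc T. Cazenave}, {\em Semilinear Schr\"odinger Equations}, Courant
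Lecture Notes in Mathematics 10, American Mathematical Society, 2003.

\bibitem{CDW} {\sc T. Cazenave, F. Dickstein, and F. B. Weissler}, {\em
Non-regularity in H\"older and Sobolev spaces of solutions to the semilinear heat and
Schr\"odinger equations}, arXiv:1503.08954.

\bibitem{Coe} {\sc J. Coe}, {\em Singular evolution of Gaussian measures under
energy-critical and supercritical nonlinear Schr\"odinger equations},
arXiv:2611.03065.

\bibitem{CT} {\sc J. Coe and L. Tolomeo}, {\em Sharp quasi-invariance threshold for
the cubic Szeg\H{o} equation}, arXiv:2404.14950.

\bibitem{DT} {\sc A. Debussche and Y. Tsutsumi}, {\em Quasi-invariance of Gaussian
measures transported by the cubic NLS with third-order dispersion on $\T$}, J. Funct.
Anal., 281 (2021), Paper No.~109032.

\bibitem{ET} {\sc M. B. Erdo\u{g}an and N. Tzirakis}, {\em Talbot effect for the
cubic non-linear Schr\"odinger equation on the torus}, Math. Res. Lett., 20 (2013),
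pp.~1081--1090.

\bibitem{GS} {\sc I. M. Gel'fand and G. E. Shilov}, {\em Generalized Functions,
Vol.~1}, Academic Press, 1964.

\bibitem{Kato} {\sc T. Kato}, {\em On nonlinear Schr\"odinger equations}, Ann. Inst.
H. Poincar\'e Phys. Th\'eor., 46 (1987), pp.~113--129.

\bibitem{Kn1} {\sc A. Knezevitch}, {\em Transport of low regularity Gaussian measures
for the 1d quintic nonlinear Schr\"odinger equation}, NoDEA Nonlinear Differential
Equations Appl., 32 (2025); arXiv:2406.07116.

\bibitem{Kn2} {\sc A. Knezevitch}, {\em Qualitative quasi-invariance of low
regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation},
arXiv:2502.17094.

\bibitem{Kn3} {\sc A. Knezevitch}, {\em Quantitative quasi-invariance of Gaussian
measures below the energy level for the 1D generalized nonlinear Schr\"odinger
equation and application to global well-posedness}, arXiv:2506.12582.

\bibitem{Luo} {\sc Y. Luo}, {\em Almost sure local well-posedness for the nonlinear
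Schr\"odinger equations on $\T^d$ with non-algebraic nonlinearity},
arXiv:2608.04643.

\bibitem{McC} {\sc R. McConnell}, {\em Nonlinear smoothing for the periodic
generalized nonlinear Schr\"odinger equation}, J. Differential Equations, 341 (2022),
pp.~353--379.

\bibitem{OST} {\sc T. Oh, P. Sosoe, and N. Tzvetkov}, {\em An optimal regularity
result on the quasi-invariant Gaussian measures for the cubic fourth order nonlinear
Schr\"odinger equation}, J. \'Ec. polytech. Math., 5 (2018), pp.~793--841.

\bibitem{PT} {\sc B. Pineau and M. A. Taylor}, {\em On the optimal Sobolev threshold
for evolution equations with rough nonlinearities}, arXiv:2505.14966.

\bibitem{PTV} {\sc F. Planchon, N. Tzvetkov, and N. Visciglia}, {\em Transport of
Gaussian measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann.,
378 (2020), pp.~389--423.

\bibitem{ST} {\sc C. Sun and N. Tzvetkov}, {\em Quasi-invariance of Gaussian measures
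for the $3d$ energy critical nonlinear Schr\"odinger equation}, arXiv:2308.12758.

\bibitem{TV} {\sc L. Tolomeo and N. Visciglia}, {\em Quasi invariant Gaussian
measures for the nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2512.13113.

\bibitem{Tz} {\sc N. Tzvetkov}, {\em Quasiinvariant Gaussian measures for
one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma, 3
(2015), Paper No.~e28.

\bibitem{Zy} {\sc A. Zygmund}, {\em On Fourier coefficients and transforms of
functions of two variables}, Studia Math., 50 (1974), pp.~189--201.

\end{thebibliography}

\end{document}
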